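\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sint}{\operatorname{int}}
\newcommand{\GW}{\operatorname{GW}}

\title{Symplectic leaves and non-leaves in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which manifolds are leaves of symplectic foliations on closed manifolds, with no restriction on the codimension.
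We show that a symplectic form with an exhaustion of contact type can be deformed to the form of a leaf, and that a single closed foliated manifold contains all Liouville manifolds of a given dimension as leaves.
The same construction shows that every connected manifold is diffeomorphic to a leaf of a smooth foliation on a closed manifold.
In the opposite direction, we construct strongly geometrically bounded symplectic manifolds, in every even dimension at least six, which are not symplectomorphic to a leaf in any codimension.
\end{abstract}

\section*{Introduction}

Sondow \cite{Son75} asked which open manifolds occur as leaves of foliations on closed manifolds.\footnote{Manifolds, foliations and forms are of class $C^\infty$. A \emph{symplectic foliation} is a foliation with a leafwise symplectic form, that is, a regular Poisson structure. By a \emph{symplectic leaf} we mean a leaf of such a foliation, of any codimension, on a closed manifold. The manifolds $W$ to be realized as leaves are connected.}
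In codimension one all open surfaces occur \cite{CC87}, while in higher dimensions there are many non-leaves \cite{Ghy85,INTT85,AH96,MS18}.
Some codimension-one non-leaves are leaves in codimension two \cite{Men24}.
The known obstructions valid in every codimension, such as the entropy of Attie and Hurder \cite{AH96}, concern the quasi-isometry type of a metric.
On the other hand, every manifold of bounded geometry is a leaf of a compact foliated \emph{space} \cite{AB17}.
To our knowledge, it has remained open whether every manifold is a leaf of some foliation on a closed manifold.

The symplectic version of the problem was introduced, in codimension one, by Gironella and Toussaint \cite{GT25}.
They observe that a symplectic leaf is \emph{strongly geometrically bounded} (SGB): it has a compatible almost complex structure whose metric has sectional curvature bounded above and positive injectivity radius.
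This holds in any codimension, for the restriction of any compatible leafwise almost complex structure.
Their results involve \emph{exhaustions of contact type}, namely exhaustions by compact domains $\emptyset=K_0\subset K_1\subset\cdots$, with $K_i\subset\sint K_{i+1}$, whose boundaries are of convex contact type.
They prove that a form with such an exhaustion is homotopic to an SGB one \cite[Theorem 1]{GT25}.
They also find SGB manifolds which are not diffeomorphic \cite[Theorem 2]{GT25}, or not symplectomorphic \cite[Theorem 5]{GT25}, to leaves of codimension one.
We consider the following question:
\begin{center}
\emph{Which (symplectic) manifolds are leaves when the codimension is arbitrary?}
\end{center}

Our first result strengthens \cite[Theorem 1]{GT25}: under the same hypothesis, the deformed form is that of an actual leaf.
We say that $(W,\omega)$ has \emph{conical ends} if, outside a compact set, it is $(\Sigma\times[0,\infty),d(e^t\alpha))$ for a closed contact manifold $(\Sigma,\alpha)$.
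A leaf is \emph{proper} if it is embedded.

\begin{thm}\label{thm:leaf}
For each $n$ there is a closed manifold $M_n$, of dimension $O(n^2)$, with the following property.
Let $(W^{2n},\omega)$ admit an exhaustion of contact type.
Then $\omega$ is homotopic through symplectic forms, relative to any given compact set, to a form $\omega'$ such that $(W,\omega')$ is symplectomorphic to a proper leaf of a symplectic foliation on $M_n$.
If $(W,\omega)$ has conical ends, then it is itself symplectomorphic to such a leaf.
\end{thm}

In particular, the non-leaves of \cite[Corollary 3]{GT25}, such as the one-point blowup of $\C^n$, are symplectic leaves. So \cite[Theorem 2]{GT25} does not extend to arbitrary codimension.

A \emph{Liouville manifold} is an exact symplectic manifold $(W,d\lambda)$ whose Liouville field is complete and points outwards along the boundaries of a compact exhaustion \cite{CE12}. It need not be of finite type.
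For these manifolds no deformation is needed, and one foliation suffices for all of them.

\begin{thm}\label{thm:liouville}
For each $n$ there is a symplectic foliation on a closed manifold of dimension $O(n^2)$ such that every $2n$-dimensional Liouville manifold is symplectomorphic to one of its proper leaves.
\end{thm}

Without symplectic forms, the construction needs no hypothesis. This answers Sondow's question when the codimension is unrestricted.

\begin{thm}\label{thm:smooth}
For each $d$ there is a smooth foliation on a closed manifold of dimension $O(d^2)$ such that every connected $d$-manifold is diffeomorphic to one of its proper leaves.
\end{thm}

One might now expect every SGB manifold to be a symplectic leaf.
This is false: in dimension at least six, \cite[Theorem 5]{GT25} extends from codimension one to all codimensions at once, provided one also blows up along submanifolds.

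\begin{thm}\label{thm:nonleaf}
Let $(W,\omega)$ be an open symplectic manifold of dimension $2n\geq6$ with an exhaustion of contact type.
There is an SGB symplectic manifold $(W',\omega')$, with $W'$ obtained from $W$ by iterated complex blowups over a discrete set of points, which is not symplectomorphic to a leaf of a symplectic foliation of any codimension on a closed manifold.
The manifold $W'$ is nevertheless diffeomorphic to a symplectic leaf.
\end{thm}

Thus the deformation in Theorem~\ref{thm:leaf} cannot be omitted, even for SGB forms, and Question Q2 of \cite{GT25} has a positive answer in arbitrary codimension.

To prove the first three theorems, we thicken $W$ to an open subset of a closed manifold and rescale its tangent vectors so that they vanish to infinite order at the boundary.
We then lift them to nowhere vanishing vector fields, using an action of the affine group on a compact homogeneous space.
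The stretching of $\omega$ along contact collars is that of \cite{GT25}, which is modelled on Greene's theorem \cite{Gre78}; see \cite{MN15} for a conformal version of the latter.
Poisson structures vanishing to infinite order along a contact boundary appear in \cite{CM22}.
Removing the singularities of a foliation by adding dimensions is the idea of the regularisation of del Pino and Witte \cite{PW22}, and leaves which flatten out as they grow appear in Sullivan's example \cite{Sul76}.

Theorem~\ref{thm:nonleaf} rests on a parameter count, in the spirit of \cite{AH96}: in codimension $q$, the areas of nearby spheres depend on only $q$ parameters.
We use holomorphic curves to force many spheres to lie near each other for every geometrically bounded almost complex structure. Groman \cite{Gro26} uses holomorphic discs in a similar way to bound distances.

Three questions remain open here.
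We do not determine the least codimension in Theorems~\ref{thm:leaf}--\ref{thm:smooth}, although by \cite{GT25,Ghy85} codimension one does not suffice in general.
We do not know whether Theorem~\ref{thm:nonleaf} holds in dimension four.
Finally, we do not know whether every manifold with an SGB form is diffeomorphic to a symplectic leaf; by Theorem~\ref{thm:leaf}, a counterexample carries no form with an exhaustion of contact type.

\paragraph*{Outline}
Section~\ref{sec:moderate} constructs the rescaling functions, and Section~\ref{sec:compact} uses them to compactify foliations.
Theorem~\ref{thm:leaf} is proved in Section~\ref{sec:sympl}, and Theorems~\ref{thm:liouville} and~\ref{thm:smooth} in Section~\ref{sec:universal}.
Section~\ref{sec:obstruction} gives an obstruction valid in every codimension, which Section~\ref{sec:blowup} applies to prove Theorem~\ref{thm:nonleaf}.

\section{Functions of moderate growth}\label{sec:moderate}

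Let $X$ be a closed manifold, $U\subset X$ an open set and $r\colon U\to[0,\infty)$ a smooth proper function.
Given a smooth function $u\colon[0,\infty)\to(0,1]$, we put $\mu=u\circ r$.

\begin{definition}
A function $a\in C^\infty(U)$ is \emph{moderate} if $\mu^\varepsilon Da$ is bounded for every $\varepsilon>0$ and every differential operator $D$ with smooth coefficients on $X$.
A section over $U$ of a vector bundle on $X$ is moderate if its components are, after embedding the bundle in a trivial bundle over $X$.
\end{definition}

Sums and products of moderate functions are moderate, and so are their derivatives along vector fields on $X$.
If $a\geq1$ is moderate, then so is $1/a$.

\begin{lemma}\label{lem:moderate}
Fix finitely many sections over $U$ of vector bundles on $X$, an integer $T\geq0$ and a positive continuous function $c$ on $[T+1,\infty)$.
There is a non-increasing $u$, tending to $0$, with $u=1$ on $[0,T]$ and $u\leq c$ on $[T+1,\infty)$, such that:
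\begin{enumerate}[label=(\roman*)]
\item the given sections and $\log\mu$ are moderate;
\item if $a$ is moderate, then the extension of $\mu a$ by zero is smooth on $X$ and vanishes to infinite order along $X\setminus U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth non-increasing function $\chi$ which equals $1$ on $(-\infty,0]$, equals $e^{-1/(1-t)}$ for $t<1$ close to $1$, and vanishes on $[1,\infty)$.
Then $|\chi^{(l)}|\leq C_{l,\varepsilon}\chi^{1-\varepsilon}$ for all $l$ and $0<\varepsilon<1$.
Put
\[
u(t)=\sum_{i\geq T}\delta_i\,\chi(t-i),\qquad \delta_i>0,\quad \sum_{i\geq T}\delta_i=1.
\]
By concavity of $x\mapsto x^{1-\varepsilon}$ we have $|u^{(l)}|\leq C_{l,\varepsilon}u^{1-\varepsilon}$.
Each derivative of $\log u$ of positive order is a polynomial in the quotients $u^{(l)}/u$.
Hence $\log u$ and all its derivatives are $O(u^{-\varepsilon})$ for every $\varepsilon>0$.

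On $[j,j+1]$ we have $u\leq\sum_{i\geq j}\delta_i$.
So the $\delta_i$ can be chosen to make $u$ smaller on $[T+1,\infty)$ than any given positive continuous function.
Fix a metric on $X$. Let $b(t)\geq t$ be a continuous function which bounds, on the compact set $\{r\leq t\}$, the covariant derivatives of order at most $t$ of $r$ and of the components of the given sections.
Arrange that $u\leq\min(c,e^{-b})$ on $[T+1,\infty)$.
Each of these derivatives is then bounded by $|\log\mu|$ outside a compact subset of $U$.
Thus $r$ and the given sections are moderate, and by the chain rule so is $\log\mu$.

If $a$ is moderate, every derivative of $\mu a=e^{\log\mu}a$ is $\mu$ times a moderate function, and hence is $O(\mu^{1/2})$.
Since $r$ is proper, all these derivatives tend to zero at $\partial U$.
This proves (ii).
\end{proof}

\section{Compactification of foliations}\label{sec:compact}

In this section $(V,\F)$ is a foliated manifold of dimension $N$, not necessarily compact, with leaves of dimension $d$.
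We construct a foliation on a closed manifold which contains a copy of each leaf of $\F$.
Fix a proper embedding $f\colon V\to\R^{m_2}$, with $m_2=2N+1$.

\begin{lemma}\label{lem:thicken}
There are a closed manifold $X$ of dimension $N+\ell=O(N^2)$ and a subbundle $E\subset X\times\R^{m_1}$ of rank $d$, with $m_1=O(N)$, both depending only on $N$ and $d$, such that the following holds.
The manifold $V\times\R^\ell$ embeds as an open set $U\subset X$, and $E|_U$ is isomorphic to the pullback of $T\F$.
If $T\F$ is Hermitian, the same holds with a Hermitian bundle $E$ and a unitary isomorphism.
\end{lemma}

\begin{proof}
Let $\mathbb G$ be a product of two Grassmannians whose tautological bundles $E$ and $\tau$ classify, over $N$-dimensional manifolds, bundles of real rank $d$ and $N$ respectively.
In the Hermitian case the first factor is a complex Grassmannian.
We can take $\dim\mathbb G=O(N^2)$ and $E$ inside a trivial bundle of rank $O(N)$.
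Let $\nu$ be the normal bundle of an embedding of $\mathbb G$ in $\R^{2\dim\mathbb G+1}$, and put $\eta=\tau\oplus\nu\oplus\R^{m_2}$.
Let $X$ be the fibrewise one-point compactification of $\eta$, and pull $E$ back to $X$.
The tangent bundle of the total space of $\eta$ is the pullback of $\tau\oplus\R^\ell$, for some $\ell>N$.

Let $\kappa\colon V\to\mathbb G$ classify the pair $(T\F,TV)$.
The map $x\mapsto(\kappa(x);0,0,f(x))$ embeds $V$ properly in $\eta$, and its normal bundle $\nu_V$ satisfies $TV\oplus\nu_V\cong TV\oplus\R^\ell$.
So $\nu_V$ is stably trivial. It has rank $\ell>N$, hence it is trivial.
Let $U$ be a tubular neighborhood.
\end{proof}

We foliate $U$ by the leaves $L\times\{s\}$ and still call this foliation $\F$.
Let $\rho_0\colon E|_U\to T\F\subset TX|_U$ be the isomorphism given by the lemma.
Put $\R^m=\R^{m_1}\oplus\R^{m_2}$, regard $E$ as a subbundle of $X\times\R^m$, and define $F\colon U\to\R^m$ by $F(x,s)=(0,f(x))$.

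There is a smooth map $R_0\colon U\to GL_m(\R)$ with
\begin{equation}\label{eq:R0}
R_0e=dF(\rho_0e)\qquad\text{for all }e\in E|_U.
\end{equation}
Indeed, let $\phi=df\circ\rho_0\colon E|_U\to\R^{m_2}$, let $\phi^+$ be a smooth left inverse of $\phi$, and let $\Pi\colon\R^{m_1}\to E$ be the orthogonal projection.
Then we can take for $R_0$ the shear $(y,z)\mapsto(y,z+\phi\Pi y)$ followed by the shear $(y,z)\mapsto(y-\phi^+z,z)$.

By a theorem of Borel \cite{Bor63}, $SL_{m+2}(\R)$ has a discrete cocompact subgroup $\Gamma$.
Put $Q=\Gamma\backslash SL_{m+2}(\R)$.
The affine group $H=GL_m(\R)\ltimes\R^m$ embeds in $SL_{m+2}(\R)$ by
\[
(R,b)\longmapsto\begin{pmatrix}R&b&0\\0&1&0\\0&0&(\det R)^{-1}\end{pmatrix},
\]
so it acts on $Q$ from the right, and this action is locally free.
Each nonzero $\xi\in\mathfrak h=\mathfrak{gl}_m(\R)\oplus\R^m$ therefore generates a nowhere vanishing vector field $\xi_Q$.
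The closed manifold $M=X\times Q$ has dimension $O(N^2)$. Let $p\colon M\to X$ be the projection.

\begin{prop}\label{prop:compact}
Let $\mu$ be given by Lemma~\ref{lem:moderate}, and chosen so that $\rho_0$, $R_0$ and $R_0^{-1}$ are moderate.
Let $B$ be an automorphism of $E|_U$ such that $B$ and $B^{-1}$ are moderate, and put $\rho=\mu\rho_0B$.
There are a foliation $\G$ of $M$ and an isomorphism $\hat\rho\colon p^*E\to T\G$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The set $U\times Q$ is saturated, and on it $dp\circ\hat\rho=\rho$. Its leaves are graphs over the leaves of $\F$ of smooth maps $U\to Q$.
\item Every other leaf lies in a fibre $\{x\}\times Q$, on which the vector fields $\hat\rho(e)$, $e\in E_x$, commute.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:moderate}(ii), $\rho$ extends by zero to a smooth map $E\to TX$.
Extend $B$ by the identity of $E^\perp$ to a map $\widetilde B\colon U\to GL_m(\R)$, and put
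\[
R=\mu R_0\widetilde B,\qquad \Phi=(R,F)\colon U\to H.
\]
By \eqref{eq:R0} we have $Re=dF(\rho e)$ for $e\in E|_U$.
The Maurer--Cartan form of $\Phi$ is $\Phi^{-1}d\Phi=(R^{-1}dR,R^{-1}dF)$, so
\[
\Theta(e):=(\Phi^{-1}d\Phi)(\rho e)=\bigl((R^{-1}dR)(\rho e),\;e\bigr).
\]
The form
\[
R^{-1}dR=d\log\mu\cdot\id+(R_0\widetilde B)^{-1}d(R_0\widetilde B)
\]
is moderate.
Hence the first component of $\Theta$ is $\mu$ times a moderate section, and it extends by zero, vanishing to infinite order along $X\setminus U$.
Thus $\Theta$ extends to a smooth bundle map $E\to X\times\mathfrak h$. This map is injective, since its second component is the inclusion.
Define
\[
\hat\rho(e)=\bigl(\rho e,\;\Theta(e)_Q\bigr)\in TX\oplus TQ.
\]
The action is locally free, so $\hat\rho$ is injective at every point of $M$.

We check that its image is involutive.
On $U\times Q$ it is tangent to the foliation by the graphs
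\[
\{(x,q\Phi(x)) : x\in L\},\qquad q\in Q,\quad L\text{ a leaf of }\F.
\]
Along $(X\setminus U)\times Q$, for a section $e$ of $E$, the field $\hat\rho(e)$ agrees to infinite order with the vertical field whose restriction to $\{x\}\times Q$ is generated by the translation $e(x)\in\R^m$.
Translations commute, so $[\hat\rho(e),\hat\rho(e')]=0$ along this set.
By the Frobenius theorem, the image of $\hat\rho$ is tangent to a foliation $\G$.

Finally, $\hat\rho(e)$ projects to the vector field $\rho e$, which vanishes on $X\setminus U$.
Its flow therefore preserves each fibre over $X\setminus U$. This gives (ii) and the saturation in (i).
\end{proof}

The graph over an embedded leaf is embedded. So proper leaves of $\F$ give proper leaves of $\G$.

\section{Realization of symplectic manifolds as leaves}\label{sec:sympl}

Now let $(V,\F)$ carry a leafwise symplectic form $\omega$. In this section $d$ denotes the leafwise differential.

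\begin{definition}
A \emph{convex pair} consists of a smooth proper function $r_V\colon V\to[0,\infty)$ and a leafwise vector field $Z$, such that $Zr_V\geq0$ and the form $\lambda=\iota_Z\omega$ satisfies $d\lambda=\omega$ wherever $dr_V\neq0$.
\end{definition}

\begin{prop}\label{prop:sympl}
Fix a convex pair, a compatible leafwise almost complex structure $J$, and $T,c$ as in Lemma~\ref{lem:moderate}.
There are a function $u$ as in that lemma and a symplectic foliation on $M$ such that the following holds. Put
\begin{equation}\label{eq:stretch}
\psi=-2\log u(r_V),\qquad \omega'=e^\psi(\omega+d\psi\wedge\lambda).
\end{equation}
For every leaf $L$ of $\F$, the manifold $(L,\omega')$ is symplectomorphic to a leaf in $M$, which is proper if $L$ is.
Moreover, $M$ has a compatible leafwise almost complex structure which corresponds to $J$ at the points of $L$ where $d\psi=0$.
\end{prop}

\begin{proof}
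Use the Hermitian case of Lemma~\ref{lem:thicken}, so that $\rho_0^*\omega$ is the fibrewise symplectic form $\omega_E$ of $E$.
Pull all the data back to $U=V\times\R^\ell$, and put $r(x,s)=r_V(x)+|s|^2$.
Choose $u$ so that $\rho_0$, $R_0$, $R_0^{-1}$ and $\rho_0^{-1}Z$ are moderate.
On $U$ put $\psi=-2\log\mu$, and define $\omega'$ by the formula in \eqref{eq:stretch}. At $s=0$ we recover the objects in the statement.

We have $Z\psi\geq0$ and $d\omega'=e^\psi d\psi\wedge(\omega-d\lambda)=0$.
Define an endomorphism of $T\F$ by $Av=v+d\psi(v)Z$. A direct computation gives
\[
A^*\omega=\omega+d\psi\wedge\lambda,\qquad A^{-1}v=v-\frac{d\psi(v)}{1+Z\psi}\,Z .
\]
In particular $\omega'$ is leafwise symplectic.
Since $\psi$ is moderate and $1+Z\psi\geq1$, both $B=\rho_0^{-1}A^{-1}\rho_0$ and $B^{-1}$ are moderate.
The map $\rho=\mu\rho_0B=\mu A^{-1}\rho_0$ satisfies
\[
\rho^*\omega'=\mu^2e^\psi\rho_0^*\omega=\omega_E.
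\]

Apply Proposition~\ref{prop:compact}, and transport the Hermitian structure of $E$ to $T\G$ by $\hat\rho$.
This gives a smooth nondegenerate leafwise form $\Omega$ on $M$ and a compatible almost complex structure.
On the leaves in $U\times Q$ we have $\Omega=p^*\omega'$, which is closed.
On each other leaf, $\Omega$ has constant coefficients in a frame of commuting vector fields, so it is closed there too.
The leaves over $L\times\{0\}$ are the required ones. On them the almost complex structure is $A^{-1}JA$, and $A=\id$ where $d\psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leaf}]
Take $V=W$, foliated by a single leaf. Then $M$ depends only on $n$.
Choose disjoint collars $\partial K_i\times(-\varepsilon_i,\varepsilon_i)$ on which $\omega=d(e^t\alpha_i)$.
Let $r_V$ equal $i$ on the part of $K_{i+1}\setminus K_i$ outside the collars. On the $i$-th collar, let it be a non-decreasing function of $t$ which passes from $i-1$ to $i$ within $|t|\leq\varepsilon_i/2$.
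Let $Z$ be a non-negative multiple of $\partial_t$, supported in the collars and equal to $\partial_t$ near $|t|\leq\varepsilon_i/2$.
This is a convex pair, so Proposition~\ref{prop:sympl} realizes $(W,\omega')$ as a proper leaf.

Replacing $\psi$ by $\theta\psi$ in the formula for $\omega'$, with $\theta\in[0,1]$, gives a path of symplectic forms from $\omega$ to $\omega'$.
If $T$ is large, this path is constant on any given compact set.

If $W$ has conical ends, let $r_V$ instead be a proper non-decreasing function of $t$ on the ends, vanishing for $t\leq1$ and on the compact part. Let $Z$ be a cutoff of $\partial_t$ with $Z=\partial_t$ for $t\geq1/2$.
Then $\omega'=d(e^{t+\psi(t)}\alpha)$ on the ends and $\omega'=\omega$ elsewhere.
The map $(y,t)\mapsto(y,t+\psi(t))$, extended by the identity, is a symplectomorphism from $(W,\omega')$ to $(W,\omega)$.
\end{proof}

\section{Universal foliations}\label{sec:universal}

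We now apply the preceding results to a manifold $V$ which contains all the desired leaves.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
An \emph{extension} of a compact $d$-manifold $K$, possibly empty or with boundary, is a compact $d$-manifold containing $K$ in its interior.
Up to diffeomorphisms fixing $K$ pointwise, there are countably many extensions.
Indeed, there are countably many compact manifolds $K'$ and countably many isotopy classes of embeddings $K\to\sint K'$, and isotopic embeddings differ by a diffeomorphism of $K'$.

Form a countable rooted tree whose vertices $v$ carry compact manifolds $K_v$. The root carries $\emptyset$, and the children of $v$ carry representatives of the extensions of $K_v$.
By induction along a compact exhaustion, every $d$-manifold is diffeomorphic to the union of the $K_v$ along an infinite branch.

Choose bounded open intervals $I_v\subset\R$ such that the intervals of the children of $v$ have pairwise disjoint closures contained in $I_v$.
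Glue the manifolds $\sint K_v\times I_v$ by identifying $\sint K_v\times I_w$ with its image in $\sint K_w\times I_w$ whenever $w$ is a descendant of $v$.
The result $V$ is second countable and has a submersion to $\R$.
It is Hausdorff, because two points in the same fibre lie in a common piece.
For every infinite branch the intersection of the $I_v$ is nonempty, and the fibre over any of its points is the union of the $K_v$ along the branch.

Foliate $V$ by the components of the fibres. Apply Proposition~\ref{prop:compact} with $B=\id$ and any proper function $r$.
\end{proof}

For the symplectic version we need a standard fact about rescaling.

\begin{lemma}\label{lem:rescale}
Let $d\lambda$ be symplectic on $W$, with Liouville field $Z$, and let $\psi\geq0$ satisfy $Z\psi\geq0$.
Then $d(e^\psi\lambda)$ is symplectic, with Liouville field $Z'=Z/(1+Z\psi)$.
If $\psi$ is proper, then $Z'$ is complete.
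If $Z$ is complete, then $d(e^\psi\lambda)$ and $d\lambda$ are symplectomorphic.
\end{lemma}

\begin{proof}
The first assertion follows from the computation in Proposition~\ref{prop:sympl} and from $\iota_Zd(e^\psi\lambda)=(1+Z\psi)e^\psi\lambda$.
The second follows from $0\leq Z'\psi\leq1$.

If $Z$ has a complete flow $Z^t$, the map $x\mapsto Z^{\psi(x)}(x)$ pulls $\lambda$ back to $e^\psi\lambda$, so it is a local diffeomorphism.
On an orbit $\gamma$ it is given by $t\mapsto t+\psi(\gamma(t))$. This map has derivative at least $1$ and commutes with translation by any period of $\gamma$.
So our map is bijective on every orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
Repeat the construction of the tree, with each vertex now carrying a $2n$-dimensional Liouville domain $(K_v,\lambda_v)$.
For each representative extension $K'$ of $K_v$, take as children of $v$ a countable $C^\infty$-dense set of Liouville domain structures on $K'$ extending $\lambda_v$.
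The resulting $V$ has a leafwise Liouville form, with leafwise Liouville field $Z$.

On each piece $\sint K_v\times I_v$ consider products $\chi(x)\kappa(s)$ of non-negative compactly supported functions, where $\chi$ equals $1$ outside a collar of $\partial K_v$ and $Z\chi\leq0$.
Countably many of these have positivity sets covering $V$.
Their sum, with sufficiently small positive coefficients, is a smooth function $h\colon V\to(0,1]$ which tends to $0$ at infinity and satisfies $Zh\leq0$.
Thus $(-\log h,Z)$ is a convex pair.
We claim that the foliation given by Proposition~\ref{prop:sympl} has the required property.

Let $(W,\lambda)$ be a Liouville manifold, exhausted by Liouville domains $K_i$.
Choose a positive continuous function $\epsilon$ so small that every $\lambda'$ with $|j^1(\lambda'-\lambda)|<\epsilon$ is a Liouville form whose field points outwards along all the $\partial K_i$.
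We modify $\lambda$ inductively within this convex set.
Suppose that $K_i$, with the current form, is identified with a vertex of the tree.
By density, an arbitrarily small change of the form on $K_{i+1}$, vanishing on $K_i$, extends this to an identification of $K_{i+1}$ with a child of that vertex.
Extend the change to a small form supported in $K_{i+2}$.
In the limit we obtain a form $\lambda^*$ in the convex set such that $(W,\lambda^*)$ is a fibre of $V$.
Hence $(W,d(e^\psi\lambda^*))$ is a proper leaf in $M$, for a proper function $\psi\geq0$ which is non-decreasing along the Liouville field of $\lambda^*$.

Join $\lambda$ to $\lambda^*$ linearly, and then to $e^\psi\lambda^*$ through the forms $e^{\theta\psi}\lambda^*$.
After reparametrization this is a smooth path $\lambda_t$, $t\in[0,1]$, whose Liouville fields $Z_t$ point outwards along every $\partial K_i$.
The field $Z_0$ is complete by assumption, and $Z_1$ is complete by Lemma~\ref{lem:rescale}.
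Choose a proper function $\varphi\geq0$, locally constant outside thin collars of the $\partial K_i$, with $Z_t\varphi\geq0$ for all $t$.
By Lemma~\ref{lem:rescale}, $e^\varphi\lambda_t$ is a smooth path of Liouville manifolds with a common convex exhaustion.
The endpoints of such a path are symplectomorphic \cite[Proposition 11.8]{CE12}.
By Lemma~\ref{lem:rescale} again, they are symplectomorphic to $(W,d\lambda)$ and to the leaf $(W,d(e^\psi\lambda^*))$ respectively.
\end{proof}

\section{An obstruction in every codimension}\label{sec:obstruction}

In this section $(M,\F,\omega)$ is any symplectic foliation of codimension $q$ on a closed manifold.

\begin{lemma}\label{lem:null}
For $k>q$, the following subset of $\R^k$ has Lebesgue measure zero:
\[
\mathcal P_k=\bigl\{(\omega(A_1),\dots,\omega(A_k)) : A_1,\dots,A_k\in\pi_2(L)\text{ for some leaf }L\bigr\}.
\]
\end{lemma}

\begin{proof}
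Let $\Sigma$ be the connected sum of $k$ copies of $S^2\times S^2$, and let $\sigma_j$ be a sphere $S^2\times\{\mathrm{pt}\}$ in the $j$-th summand.
The manifold $\Sigma$ maps to a wedge of $k$ spheres, sending $\sigma_j$ with degree one to the $j$-th sphere.
So every point of $\mathcal P_k$ has the form $\operatorname{per}(w)=(\int_{\sigma_j}w^*\omega)_j$, for a smooth map $w$ from $\Sigma$ to a leaf.

Fix such a map $w$.
Exponentiate along a complement of $T\F$, and pull $\F$ back to a neighborhood of the zero section in the pullback of this complement to $\Sigma$.
The zero section is a closed simply connected leaf.
Reeb stability gives a smooth map $\hat w\colon\Sigma\times D^q\to M$ with $\hat w(\cdot,0)=w$, such that each $\hat w(\cdot,z)$ is tangent to $\F$ and each $\hat w(x,\cdot)$ is transverse to $\F$.

Let $w'$ be a smooth map to a leaf which is $C^0$-close to $w$ in $M$.
By the inverse function theorem, $w'(x)$ is joined by a short leafwise geodesic to a point $\hat w(x,z(x))$, with $z$ and the geodesic depending smoothly on $x$.
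The map $x\mapsto\hat w(x,z(x))$ is tangent to $\F$, so $z$ is constant.
Thus $w'$ is homotopic in its leaf to $\hat w(\cdot,z)$.
It follows that $\operatorname{per}(w')$ lies in the image of the smooth map
\[
D^q\to\R^k,\qquad z\mapsto\operatorname{per}(\hat w(\cdot,z)),
\]
and this image has measure zero.
The space of all maps $w$ is separable and metrizable in the $C^0$ topology, so countably many such neighborhoods cover it.
\end{proof}

The set $\mathcal P_k$ may well be dense. To use the lemma we need a compactness statement.
By a \emph{rational curve} we mean a nonconstant stable holomorphic map of genus zero.
A \emph{$k$-chain} is a sequence $C_1,\dots,C_k$ of rational curves such that $C_j$ meets $C_{j+1}$ for all $j<k$.

\begin{prop}\label{prop:chains}
Let $J$ be a compatible leafwise almost complex structure, and let $k>q$.
The set of area vectors $(\omega(C_1),\dots,\omega(C_k))$ of $k$-chains of $J$-holomorphic curves in leaves has closure of measure zero.
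\end{prop}

\begin{proof}
Let $\nu$ be a complement of $T\F$.
Along the zero section $M$, the tangent bundle of the total space of $\nu$ is $T\F\oplus\nu\oplus\nu$.
So $J$ and its leafwise metric extend to an almost Hermitian structure near $M$ in this total space.
Leafwise curves are holomorphic for this structure and lie in the compact set $M$. Their area is the integral of $\omega$.

Consider a sequence of $k$-chains whose area vectors converge.
Nonconstant spheres in $M$ have area bounded below, so the number of nonconstant components is bounded.
We apply to each component Gromov's compactness theorem for spheres of bounded area in a compact subset of an almost Hermitian manifold \cite[Chapter V]{Hum97}.
A subsequence converges to a finite union of spheres, with convergence of the areas and Hausdorff convergence of the images.

The convergence is smooth away from finitely many points, so each limit sphere is tangent to $\F$.
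The union of all the limit spheres is connected, so it lies in a single leaf.
Hence the limit of the area vectors belongs to $\mathcal P_k$, and Lemma~\ref{lem:null} applies.
\end{proof}

\section{Symplectic non-leaves via iterated blowups}\label{sec:blowup}

We construct a local model which forces a $k$-chain with freely varying areas. Throughout, $n\geq3$.

\begin{lemma}\label{lem:model}
For each $k\geq1$ there is a complex manifold $Y$, obtained from $\C^n$ by blowups along compact smooth centres over the origin, with the following data: classes $f_1,\dots,f_{k+1}\in H_2(Y)$ with $c_1(f_j)=1$; irreducible compact divisors $\Delta_1,\dots,\Delta_k$; and a smooth family of K\"ahler forms $\omega_a$, standard outside the unit ball, with $a$ in a closed cube $P_k\subset\R^k$.
For $1\leq j\leq k$:
\begin{enumerate}[label=(\roman*)]
\item $\omega_a(f_j)=a_j$, $\;\Delta_j\cdot f_j=-1$ and $\Delta_j\cdot f_{j+1}=1$;
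\item every rational curve in class $f_j$ lies in $\Delta_j$;
\item a nonempty open part of $\Delta_j$ is smooth and ruled by embedded spheres in class $f_j$, with normal bundle $\OO^{n-2}\oplus\OO(-1)$, and no other rational curve in class $f_j$ meets this part.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0$ be the blowup of $\C^n$ at the origin, $D_0$ its exceptional divisor and $S_1\subset D_0$ a hyperplane.
Suppose that $S_j\subset Y_{j-1}$ is a connected projective submanifold of dimension $n-2$.
Let $Y_j$ be the blowup along $S_j$. Its exceptional divisor is a $\mathbb P^1$-bundle $p_j\colon D_j\to S_j$.
Choose a general very ample hypersurface $H_j\subset S_j$, or a general point if $n=3$, and put $S_{j+1}=p_j^{-1}(H_j)$.
Let $Y=Y_{k+1}$, and write $[D_i]$ for the class of the total transform of $D_i$.

All later centres lie over $S_{j+1}$, so a general fibre of $p_j$ lifts to $Y$. Let $f_j$ be its class.
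Its normal bundle is $\OO^{n-2}\oplus\OO(-1)$. We have $c_1(f_j)=1$ and $[D_i]\cdot f_j=-\delta_{ij}$.

For each blowup there is a closed real $(1,1)$-form $\eta_i$, supported near $D_i$ and Poincar\'e dual to $-[D_i]$, such that adding a small positive multiple of $\eta_i$ to the pullback of a given K\"ahler form gives a K\"ahler form \cite[\S3.3.3]{Voi02}.
Hence $\omega_{std}+\sum_{i=0}^{k+1}a_i\eta_i$, with all forms pulled back to $Y$, is K\"ahler for a nonempty open set of coefficients.
Fix $a_0$ and $a_{k+1}$, and let the other coefficients range over a small cube. Then $\omega_a(f_j)=a_j$.

Let $D_j'\subset Y_{j+1}$ be the proper transform of $D_j$, and let $\Delta_j$ be its preimage in $Y$.
The centre $S_{j+2}$ contains whole fibres of $p_{j+1}$, so it is not contained in $D_j'$.
Since the $H_i$ are general, it follows by induction that no later centre is contained in the preimage of $D_j'$.
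So $\Delta_j$ is irreducible, of class $[D_j]-[D_{j+1}]$. This proves (i).

Let $C$ be a rational curve in class $f_j$.
Its image in the K\"ahler manifold $Y_{j-1}$ is null-homologous, hence a point.
Its pushforward to $Y_j$ is therefore a single fibre $\gamma=p_j^{-1}(x)$, with multiplicity one.
If $x\notin H_j$, then $C$ is the lift of $\gamma$, and this gives (iii).

Suppose that $x\in H_j$.
On $\gamma$, the normal bundle of $S_{j+1}$ in $Y_j$ is an extension of $\OO(-1)$ by the normal bundle $\OO$ of $S_{j+1}$ in $D_j$. So it is $\OO\oplus\OO(-1)$.
The pushforward $C'$ of $C$ to $Y_{j+1}$ lies in the projectivization of this bundle.
It consists of a section, given by a line subbundle $\mathcal L\subset\OO\oplus\OO(-1)$, and $l\geq0$ fibres.
Then
\[
0=[D_{j+1}]\cdot C'=\deg\mathcal L-l.
\]
Since $\deg\mathcal L\leq0$, with equality only for $\mathcal L=\OO$, we get $l=0$ and $\mathcal L=\OO$.
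This section lies in $D_j'$, which proves (ii).
\end{proof}

We use genus zero Gromov--Witten invariants, constructed in \cite{FO99} for closed symplectic manifolds and in \cite{Lu06} for geometrically bounded ones. In real dimension six the classical construction \cite{MS12} suffices.
Let $J$ be a compatible, geometrically bounded almost complex structure, and let $A$ be a homology class with $c_1(A)=1$.
The one-point invariant $\GW_A(\gamma)\in\mathbb Q$ is linear in $\gamma\in H_2$ and has two standard properties.
\begin{enumerate}[label=(GW\arabic*),leftmargin=*]
\item It does not change when $J$ is modified on a compact set.
\item Let $\gamma$ be represented by a smooth map of a closed oriented surface. If all rational curves in class $A$ meeting this surface are embedded Fredholm regular spheres, then $\GW_A(\gamma)$ is the intersection number of the surface with their evaluation map. In particular it is zero if there are no such curves.
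\end{enumerate}
The compactness needed here comes from the monotonicity estimate \cite[Propositions 4.3.1 and 4.4.1]{Sik94}.
It says that a closed connected $J$-holomorphic curve which meets a compact set $K$ stays in a neighborhood of $K$ whose radius depends only on the area of the curve and on the bounds for $J$.
The estimate uses $J$ only on a slightly larger neighborhood.

\begin{proof}[Proof of Theorem~\ref{thm:nonleaf}]
\emph{Construction of $W'$.}
For each $k$, choose $\Lambda_k>0$ so large that all the metrics of $\Lambda_k\omega_a$, $a\in P_k$, have injectivity radius at least $1$ and curvature bounded by $1$ in absolute value.
This is possible because $P_k$ is compact and the metrics are standard outside a compact set.
Each of these rescaled models agrees with the standard $\C^n$ outside a ball of radius $\sqrt{\Lambda_k}$.
Choose a sequence $(k_i,a^i)_{i\geq1}$, with $a^i\in P_{k_i}$, such that for every $k$ the set $\{a^i:k_i=k\}$ is dense in $P_k$.

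Choose a small Darboux ball in each $K_{i+1}\setminus K_i$, $i\geq1$, disjoint from the collars used in the proof of Theorem~\ref{thm:leaf}.
Choose a compatible almost complex structure which is standard on these balls, and apply Proposition~\ref{prop:sympl} as in that proof, with $T=0$.
We obtain a symplectic form and a compatible almost complex structure on $W$ which come from a leaf, and so are geometrically bounded.
The $i$-th ball remains standard, and its radius is multiplied by $1/u(i)$.
By the choice of $c$, we can make this radius larger than $\sqrt{\Lambda_{k_i}}+3$.

Replace the centre of the $i$-th ball by the model with $k=k_i$ and form $\Lambda_{k_i}\omega_{a^i}$.
Call the result $(W',\omega',J_0)$.
Every unit ball in $W'$ lies either in the unmodified part or in one of the models, so $W'$ is SGB.
The hypersurfaces $\partial K_i$ still define an exhaustion of contact type. By Theorem~\ref{thm:leaf}, $W'$ is diffeomorphic to a symplectic leaf.

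\emph{Computation of an invariant.}
Fix one of the inserted models $Y$, and let $j\leq k$.
The blowdown $W'\to W$ is holomorphic and sends $f_j$ to zero.
So it maps each $J_0$-holomorphic rational curve in class $f_j$ to a point.
Such a curve meets $\Delta_j$, because $\Delta_j\cdot f_j\neq0$, and hence lies in $Y$.
Classes in $H_2(Y)$ are determined by their intersection numbers with the compact divisors $D_i$, so the curve has class $f_j$ in $Y$ as well.
Thus parts (ii) and (iii) of Lemma~\ref{lem:model} hold in $W'$.

The spheres in (iii) are regular, since their normal bundles are sums of line bundles of degree at least $-1$ \cite[\S3.3]{MS12}.
Representing $f_j$ by one of them, we get from (GW2) that
\[
\GW_{f_j}(f_j)=\Delta_j\cdot f_j=-1.
\]
The class $f_j+f_{j+1}$ has intersection number zero with $\Delta_j$.
Represent it by a surface meeting $\Delta_j$ transversally in its smooth locus. This locus is connected, so we can cancel the intersection points in pairs by tubes.
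By (ii) and (GW2), $\GW_{f_j}(f_j+f_{j+1})=0$. Therefore
\begin{equation}\label{eq:GW}
\GW_{f_j}(f_{j+1})=1,\qquad 1\leq j\leq k.
\end{equation}

\emph{The contradiction.}
Suppose that $(W',\omega')$ is a leaf of a symplectic foliation of codimension $q$ on a closed manifold.
Let $J$ be the restriction to $W'$ of a compatible leafwise almost complex structure. It is geometrically bounded.
Fix $k>q$ and an index $i$ with $k_i=k$, and consider the $i$-th model.

Let $J_1$ be a compatible almost complex structure which equals $J_0$ outside a compact set, and equals $J$ on a large compact neighborhood $\mathcal N$ of $\Delta_1\cup\dots\cup\Delta_k$.
By (GW1), equation \eqref{eq:GW} holds for $J_1$.
By (GW2), every surface in class $f_{j+1}$ then meets a $J_1$-holomorphic rational curve in class $f_j$.
Starting from any surface in class $f_{k+1}$, we obtain successively curves $C_k,C_{k-1},\dots,C_1$ in the classes $f_k,f_{k-1},\dots,f_1$. They form a $k$-chain.

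Each $C_j$ meets $\Delta_j$ and has area $\Lambda_ka^i_j$.
If $\mathcal N$ is large enough in terms of these areas and of the bounds for $J$, the monotonicity estimate confines $C_j$ to $\mathcal N$.
So the $C_j$ form a $k$-chain of $J$-holomorphic curves, with area vector $\Lambda_ka^i$.

As $i$ varies with $k_i=k$, these vectors are dense in the cube $\Lambda_kP_k$, which has positive measure.
This contradicts Proposition~\ref{prop:chains}.
\end{proof}

\end{document}
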